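\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Ren}{\mathcal{R}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Dir}{Dir}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\essinf}{ess\,inf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{\bf Harmonic maps into the Wasserstein space:\\ uniqueness and regularity through barycenters}
\author{Claude}
\date{Autonomous unpublished manuscript}
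\maketitle

\begin{abstract}
We study the harmonic maps of Brenier and Lavenant, which send an $n$-dimensional domain to the probability measures on a compact set $K$, endowed with the quadratic Wasserstein distance. We settle the open question of their uniqueness. For convex $K$ and every $n$, the Dirichlet problem has at most one solution as soon as the boundary measures are absolutely continuous on a portion of the boundary of positive area. Without this assumption uniqueness can fail on every domain. We also prove interior regularity for arbitrary boundary data and arbitrary $K$. The square root of the energy density is locally in $H^1$ in all dimensions, and the maps are H\"older continuous for $n\le5$. For every $n\ge6$ there is a discontinuous harmonic map when $K$ is a sphere, and a non-Lipschitz one when $K$ is a ball. The positive results are obtained by perturbing the occupation measure of a minimizer at random and applying Jensen's inequality to its barycenter.
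\end{abstract}

\section{Introduction}

Optimal transport joins two probability measures by a geodesic, that is, by a curve of measures of least kinetic energy. Brenier \cite{b03} proposed to replace the time interval by a domain $\Omega\subset\R^n$. One prescribes a probability measure on a set $K\subset\R^m$ at each point of $\partial\Omega$ and looks for the extension of least Dirichlet energy. The same energy is used in geometry processing to compute soft maps between surfaces \cite{sgb13}. Lavenant \cite{l19} developed the theory for convex $K$. He proved that minimizers exist and that they are the harmonic maps into the Wasserstein space in the metric sense of Korevaar and Schoen \cite{ks93} and Jost \cite{j94}.

Two basic questions remained: are these maps {\it unique}, and are they {\it regular}? For targets of nonpositive curvature, minimizers are unique and locally Lipschitz \cite{ks93}, but the curvature of the Wasserstein space has the opposite sign. The energy is convex under linear interpolation of measures, though not strictly so, and uniqueness is stated as an open question in \cite{l19}. For $n=1$ it holds if one endpoint is absolutely continuous \cite{b91,m97}. The proof describes a geodesic as a superposition of particle paths, and no such description exists for $n\ge2$ \cite{l19}. In that range, positive answers were known for special data: Dirac masses, measures on the line, and nondegenerate elliptically contoured distributions \cite{b03,l19}. For general data, the strongest result known to us is the maximum principle of \cite{l19,lmtv24}, and we know of no continuity theorem, even for $n=2$. Almgren's theory of $Q$-valued maps \cite{ds11} does not provide one, since its H\"older exponent degenerates as the number of atoms grows.

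Our first main result, Theorem~\ref{thm:unique}, answers the uniqueness question in the setting of \cite{l19}. The total variation distance between two solutions is constant in $\Omega$, and it is bounded by the singular mass of the boundary datum at almost every boundary point. Hence the classical criterion for geodesics holds in every dimension. Our second main result, Theorem~\ref{thm:reg}, needs no assumption on the datum or on the compact set $K$. It gives a weak derivative of the energy density for all $n$, and H\"older continuity with explicit exponents for $n\le5$. In this generality the bound on $n$ is optimal, by Example~\ref{ex:sphere}. Example~\ref{ex:clifford} shows that the Lipschitz estimate of \cite{ks93} fails for $n\ge6$ even when $K$ is convex. We do not decide whether continuity persists for convex $K$ when $n\ge6$, or whether the maps are Lipschitz for convex $K$ when $n\le5$.

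The method comes from the work of Henrion, Korda, Kru\v z\'ik and R\'ios-Zertuche \cite{hkkr} on relaxation gaps. They disintegrate an occupation measure, observe that its barycenter inherits the constraints that are linear in the averaged variables, and conclude by Jensen's inequality. We average the gradient variable only, and we keep the deficit in Jensen's inequality. Applied to random translations of the target, this yields a commutator estimate of the kind used by DiPerna and Lions \cite{dl89}, with minimality in place of Sobolev regularity of the velocity. Applied to random translations of the domain, twisted by infinitesimal rotations, it yields a stability inequality for the energy density.

Several other ideas are borrowed. Comparing a relaxed minimizer with its translates goes back at least to Brenier's work on incompressible flows \cite{b99}. Deducing regularity in low dimensions from a stability inequality, tested with radial weights, follows the pattern of \cite{su84,cfrs20}. The maximum principle that we use at the boundary is that of \cite{lmtv24}.

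Section~\ref{sec:statement} formulates the Dirichlet problem and the barycenter lemma. Uniqueness is proved in Section~\ref{sec:unique}. Section~\ref{sec:reg} contains the regularity theorem and the counterexamples. Section~\ref{sec:gap} draws a consequence for relaxations of constrained variational problems. Two auxiliary lemmas are proved in the appendices.

\section{Measure-valued maps and their occupation measures}\label{sec:statement}

Let $n\ge2$, let $\Omega\subset\R^n$ be a bounded connected open set with Lipschitz boundary, and let $K\subset\R^m$ be compact. On $\partial\Omega$, ``almost everywhere'' refers to the surface measure $\mathcal H^{n-1}$. We write $\PP_2$ for the probability measures on $\R^m$ with finite second moment and $W$ for the quadratic Wasserstein distance. The subset $\PP(K)$ of measures carried by $K$ is compact, and $W$ metrizes weak convergence on it. We set $\langle\psi,\nu\rangle=\int\psi\,d\nu$, $p\otimes q=pq^\top$ and $A:B=\tr(A^\top B)$. The columns of a matrix $z$ are $z_1,\dots,z_n$, and $|z|^2=z:z$. Maps that agree almost everywhere are identified.

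\begin{definition}[Occupation measures]\label{def:occ}
Let $\mu\colon\Omega\to\PP_2$, $x\mapsto\mu_x$, be a Borel map. An \emph{occupation measure} of $\mu$ is a measure $\Lambda=\Lambda_x(dy,dz)\,dx$ on $\Omega\times\R^m\times\R^{m\times n}$ with the following properties.
\begin{itemize}
\item Each $\Lambda_x$ is a probability measure with $y$-marginal $\mu_x$, and $\int(|y|^2+|z|^2)\,d\Lambda<\infty$.
\item For all $\psi\in C_c^\infty(\R^m)$ and $1\le j\le n$, in the sense of distributions on $\Omega$,
\begin{equation}\label{eq:cont}
\partial_j\langle\psi,\mu_x\rangle=\int\nabla\psi(y)\cdot z_j\,d\Lambda_x(y,z).
\end{equation}
\end{itemize}
If such a measure exists we write $\mu\in H^1$. We say that $\mu$ has \emph{trace} $b\colon\partial\Omega\to\PP(K)$ if each function $\langle\psi,\mu\rangle\in H^1(\Omega)$ has trace $\langle\psi,b\rangle$.
\end{definition}

\begin{remark}
By Green's formula and the density of sums of products $\chi(x)\psi(y)$, condition \eqref{eq:cont} together with the trace condition is equivalent to the Liouville equation
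\begin{equation}\label{eq:liouville}
\int\big(\partial_{x_j}\phi+\nabla_y\phi\cdot z_j\big)\,d\Lambda=\int_{\partial\Omega}\langle\phi(x,\cdot),b_x\rangle\,\mathbf n_j\,d\mathcal H^{n-1},\qquad \phi\in C^1_c(\R^n\times\R^m),
\end{equation}
where $\mathbf n$ is the outer normal. These are thus the relaxed occupation measures of \cite{hkkr}, with the boundary measure prescribed.
\end{remark}

\begin{definition}[Harmonic maps]
A \emph{velocity} of $\mu$ is a field $v(x,y)\in\R^{m\times n}$ such that $\delta_{v(x,y)}(dz)\,\mu_x(dy)\,dx$ is an occupation measure of $\mu$. Velocities form a closed affine subspace of $L^2(\mu_x\,dx)$. We denote by $v^\mu$ its element of least norm and set
\[
\Dir(\mu)=\int_\Omega\int|v^\mu|^2\,d\mu_x\,dx .
\]
A \emph{harmonic map} into $\PP(K)$ with trace $b$ is a minimizer of the problem
\begin{equation}\label{opt:dir}
M(b)=\inf\{\Dir(\mu)\;:\;\mu\colon\Omega\to\PP(K),\ \mu\in H^1\text{ with trace }b\}.
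\end{equation}
\end{definition}

Up to a factor $\frac12$ this is the energy of \cite{b03,l19}. If $K$ is convex and $b$ is Lipschitz, a minimizer exists \cite{l19}. The next lemma is the argument of \cite[Theorem~3.1]{hkkr}, with conditioning on $(x,y)$ instead of $x$. In particular it shows that every $\mu\in H^1$ has a velocity.

\begin{lemma}[Barycenters]\label{lem:bary}
Let $\Lambda$ be an occupation measure of $\mu$, and let $\bar z(x,y)$ be the conditional expectation of $z$ given $(x,y)$. Then $\bar z$ is a velocity of $\mu$, and
\[
\Dir(\mu)+\int|z-\bar z|^2\,d\Lambda\le\int|z|^2\,d\Lambda .
\]
\end{lemma}
\begin{proof}
The integrand in \eqref{eq:cont} is linear in $z$, so $z$ may be replaced by $\bar z$. Therefore $\Dir(\mu)\le\int|\bar z|^2d\Lambda=\int|z|^2d\Lambda-\int|z-\bar z|^2d\Lambda$.
\end{proof}

\begin{example}[Dirac masses]\label{ex:dirac}
If $u\in H^1(\Omega;\R^m)$ takes values in $K$, then $\nabla u$ is a velocity of $\delta_u$. Choosing $\psi$ linear near $K$ shows that it is the only one. Thus $\Dir(\delta_u)=\int_\Omega|\nabla u|^2$.
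\end{example}

We shall use four standard facts; see \cite[Section~3]{l19}. The first is \cite[Theorem~8.3.1]{ags} applied on lines, and the second follows from it. The third is the corresponding property of real Sobolev functions, applied to countably many $\psi$.
\begin{enumerate}[label=(S\arabic*)]
\item\label{s:lines} If $\mu\in H^1$, then on almost every line parallel to the $j$th axis $\mu$ has a locally absolutely continuous representative, with metric speed $|\partial_j\mu|=\|v^\mu_j\|_{L^2(\mu_x)}$. Conversely, a Borel map into $\PP(K)$ that has such representatives, with speeds in $L^2(\Omega)$, belongs to $H^1$.
\item\label{s:comp} If $\mu\in H^1$ and $F\colon\PP_2\to\R$ is $1$-Lipschitz, then $F\circ\mu\in H^1(\Omega)$ and $|\partial_j(F\circ\mu)|\le|\partial_j\mu|$.
\item\label{s:trace} Let $\mu\in H^1$ take values in $\PP(K)$, and consider a chart in which $\Omega$ is a Lipschitz epigraph in the direction $\mathbf d$. For almost every boundary point $\xi$ of the chart, the trace at $\xi$ is the essential limit of $\mu_{\xi+t\mathbf d}$ as $t\downarrow0$.
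\item\label{s:lsc} Let $\mu^k\colon\Omega\to\PP(K)$ have bounded energies and traces $b^k$. If $\mu^k\to\mu$ and $b^k\to b$ almost everywhere, then $\mu\in H^1$ has trace $b$ and $\Dir(\mu)\le\liminf_k\Dir(\mu^k)$.
\end{enumerate}

\section{Uniqueness -- first main result}\label{sec:unique}

For $\nu,\nu'\in\PP(K)$ let $\|\nu-\nu'\|_{\rm TV}=\frac12|\nu-\nu'|(K)\in[0,1]$, and let $\nu=\rho_\nu\,dy+\nu^{\rm s}$ be the Lebesgue decomposition of $\nu$.

\begin{theorem}\label{thm:unique}
Let $K$ be convex with nonempty interior, and let $\mu^1,\mu^2$ be harmonic maps into $\PP(K)$ with the same trace $b$. Then $\|\mu^1_x-\mu^2_x\|_{\rm TV}$ equals a constant $c$ for almost every $x\in\Omega$, and
\[
c\le\essinf_{\xi\in\partial\Omega}\,b^{\rm s}_\xi(K).
\]
\end{theorem}

\begin{proof}
We first prove that the distance is constant. Fix a ball $B\Subset\Omega$, a function $\eta\in C_c^\infty(\Omega)$ equal to $1$ on $B$, and $s>0$. Write $v^i=v^{\mu^i}$. For each $x$, draw an index $\iota$ uniformly from $\{1,2\}$, a point $Y$ with law $\mu^\iota_x$, and an independent standard Gaussian vector $Z\in\R^m$. Let $\Lambda_x$ be the law of the pair
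\[
Y_s=Y+s\eta(x)Z,\qquad z=v^\iota(x,Y)+s\,Z\otimes\nabla\eta(x).
\]
For fixed $\iota$ and $Z$, apply \eqref{eq:liouville} for $\mu^\iota$ to the test function $\phi(x,y+s\eta(x)Z)$, and then average. This shows that $\Lambda$ is an occupation measure of a map $\tilde\mu\colon\Omega\to\PP_2$ with trace $b$. As $Z$ is centered,
\[
\int|z|^2d\Lambda=M(b)+ms^2\int_\Omega|\nabla\eta|^2 .
\]
The nearest-point projection onto $K$ is $1$-Lipschitz. By \ref{s:lines}, pushing $\tilde\mu$ forward by it does not increase the energy, and it changes nothing near $\partial\Omega$. Hence $\Dir(\tilde\mu)\ge M(b)$, and Lemma~\ref{lem:bary} gives
\begin{equation}\label{eq:deficit}
\int_\Omega\E|z-\bar z(x,Y_s)|^2\,dx\le ms^2\int_\Omega|\nabla\eta|^2 .
\end{equation}

From now on let $x\in B$. Denote by $\gamma_s$ the density of $sZ$, and put
\[
\rho_i=\tfrac12\,\mu^i_x*\gamma_s,\qquad\rho=\rho_1+\rho_2,\qquad f=\frac{\rho_1}{\rho},\qquad f_0=\frac{d\mu^1_x}{d(\mu^1_x+\mu^2_x)} .
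\]
Then $\rho$ is the density of $Y_s$, both $f$ and $f_0$ take values in $[0,1]$, and $f(Y_s)=\E[f_0(Y)\mid Y_s]$. Let $\varepsilon_s(x)^2=\E|f_0(Y)-f(Y_s)|^2\le1$. A conditional expectation is a best approximation in $L^2$, so for every bounded continuous $\varphi$,
\[
\limsup_{s\to0}\varepsilon_s(x)^2\le\lim_{s\to0}\E|f_0(Y)-\varphi(Y_s)|^2=\E|f_0(Y)-\varphi(Y)|^2 .
\]
The right-hand side can be made arbitrarily small, so $\varepsilon_s(x)\to0$. Differentiating the Gaussian gives $\nabla_yf(Y_s)=-s^{-1}\E[(f_0(Y)-f(Y_s))Z\mid Y_s]$. By the Jensen and Cauchy--Schwarz inequalities, and since $|f_0-f|\le1$,
\begin{equation}\label{eq:score}
s^2\,\E|\nabla_yf(Y_s)|^2\le\varepsilon_s(x)\,\big(\E|Z|^4\big)^{1/2}.
\end{equation}

Let $\Phi\in C^2([0,1])$ and $J_s(x)=\E\,\Phi(f(Y_s))=\int\Phi(f)\rho\,dy$. Equation \eqref{eq:cont} for $\mu^1$ and $\mu^2$, tested with translates of $\gamma_s$, reads
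\[
\partial_j\rho_1=-\dv_y\big(\rho\,\E[\mathbf 1_{\iota=1}z_j\mid Y_s=y]\big),\qquad\partial_j\rho=-\dv_y(\rho\bar z_j).
\]
For fixed $y$ the function $\rho$ is bounded away from zero on $B$, so the chain rule applies:
\[
\partial_j\big(\Phi(f)\rho\big)=\Phi'(f)\,\partial_j\rho_1+\big(\Phi(f)-f\Phi'(f)\big)\,\partial_j\rho .
\]
Because $K$ is compact, all terms have Gaussian decay in $y$. Integrating by parts in $y$, we find that $J_s\in W^{1,1}(B)$ and
\[
\partial_jJ_s=\E\big[\Phi''(f(Y_s))\,\mathbf 1_{\iota=1}\,\nabla_yf(Y_s)\cdot(z_j-\bar z_j(x,Y_s))\big].
\]
Now \eqref{eq:deficit}, \eqref{eq:score} and dominated convergence yield
\[
\int_B|\nabla J_s|\,dx\le C\Big(\int_B\varepsilon_s\,dx\Big)^{1/2}\longrightarrow0\qquad(s\to0),
\]
with $C$ independent of $s$. Also $J_s(x)\to\E\,\Phi(f_0(Y))$ boundedly. This limit is therefore almost everywhere constant on $B$, hence on the connected set $\Omega$. By uniform approximation the same is true for $\Phi(t)=|2t-1|$, in which case $\E\,\Phi(f_0(Y))=\|\mu^1_x-\mu^2_x\|_{\rm TV}$.

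It remains to bound the constant $c$. Let $q=m/(m+1)$ and consider the R\'enyi entropy
\begin{equation}\label{eq:renyi}
\Ren(\nu)=-\int_K\rho_\nu^{\,q}\,dy,
\end{equation}
which is bounded and lower semicontinuous on $\PP(K)$. By Lemma~\ref{lem:max}, there is a function $h$ such that $\Ren(\mu^i_x)\le h(x)$ almost everywhere for $i=1,2$, and $h$ has nontangential limit $\Ren(b_\xi)$ at almost every $\xi\in\partial\Omega$. By \ref{s:trace} and Fubini's theorem, almost every $\xi$ is thus the limit of points $x_k\in\Omega$ such that the measures $\nu^i_k=\mu^i_{x_k}$ satisfy
\[
\nu^i_k\to b_\xi,\qquad\limsup_k\Ren(\nu^i_k)\le\Ren(b_\xi),\qquad\|\nu^1_k-\nu^2_k\|_{\rm TV}=c .
\]
We conclude by strict convexity, as in \cite{v84}. Let $p^i_k$ and $p$ be the densities of the absolutely continuous parts of $\nu^i_k$ and $b_\xi$. Lower semicontinuity along $\frac12(\nu^i_k+b_\xi)\to b_\xi$ gives
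\[
\limsup_k\int_K\Big[\Big(\frac{p^i_k+p}2\Big)^q-\frac{(p^i_k)^q+p^q}2\Big]dy\le0 .
\]
As a function of $p^i_k$, the integrand vanishes at $p$, decreases strictly to the left of $p$ and increases strictly to its right. Along a subsequence we therefore have $p^i_k\to p$ almost everywhere for both $i$. Since $1-c\ge\int\min(p^1_k,p^2_k)\,dy$, Fatou's lemma gives $1-c\ge\int p\,dy=1-b^{\rm s}_\xi(K)$.
\end{proof}

\begin{corollary}\label{cor:unique}
Let $K$ be convex with nonempty interior. If $b_\xi$ is absolutely continuous for all $\xi$ in a subset of $\partial\Omega$ of positive surface measure, then \eqref{opt:dir} has at most one minimizer. If $b$ is also Lipschitz, it has exactly one.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:unique} gives $c=0$. Existence is proved in \cite{l19}.
\end{proof}

\begin{example}[Singular data may have several harmonic extensions]
Let $m=2$, let $K$ be a large disc centered at the origin, and translate $\Omega$ so that it contains $0$. Let $u_1$ and $u_2$ be the harmonic functions with boundary values $\max(x_1,0)$ and $\max(-x_1,0)$. They are positive in $\Omega$, and $u_1u_2=0$ on $\partial\Omega$. The two maps
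\[
\mu^\pm=\tfrac12\big(\delta_{(u_1,\pm u_2)}+\delta_{-(u_1,\pm u_2)}\big)
\]
therefore have the same Lipschitz trace, and they are mutually singular at every interior point. Their energy is at most $\int(|\nabla u_1|^2+|\nabla u_2|^2)$. For any competitor $\mu$, let $w_i(x)=\int|y_i|\,d\mu_x$. Using \eqref{eq:cont} with smooth approximations of $|y_i|$, and then Jensen's inequality, we see that $w_i$ has the trace of $u_i$ and that $\int(|\nabla w_1|^2+|\nabla w_2|^2)\le\Dir(\mu)$. By Dirichlet's principle, $\mu^+$ and $\mu^-$ are both harmonic.
\end{example}

\section{Regularity}\label{sec:reg}

In this section $K$ is an arbitrary compact set, for instance a convex body or a submanifold. For a harmonic map $\mu$ with $v=v^\mu$, define
\[
g(x)=\int v^\top v\,d\mu_x\in\R^{n\times n},\qquad e=\tr g=\sum_j|\partial_j\mu|^2 .
\]
The matrix $g$ is symmetric, positive semidefinite and integrable, and $\Dir(\mu)=\int_\Omega e$.

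\subsection{An inequality for the energy density}

The first statement below is the usual consequence of inner variations. The second uses competitors that are available only because the values of $\mu$ are measures.

\begin{proposition}\label{prop:stab}
Let $\mu$ be a harmonic map into $\PP(K)$. For all $X\in C_c^\infty(\Omega;\R^n)$, $\sigma\in C_c^\infty(\Omega)$ and $a\in C^\infty(\R^n;\R^n)$,
\begin{align}
\int_\Omega e\,\dv X&=2\int_\Omega g:\nabla X,\label{eq:stat}\\
\int_\Omega e\,\dv(\sigma^2a)&\le\int_\Omega e\,|\nabla\sigma|^2+\int_\Omega\sigma^2\big(e\,|a|^2+(n-2)\,a\cdot ga\big).\label{eq:stab}
\end{align}
\end{proposition}

\begin{proof}
For small $|s|$ the map $T_s(x)=x+sX(x)$ is a diffeomorphism of $\Omega$. The map $\mu\circ T_s$ has the trace of $\mu$ and has the velocity $v(T_sx,y)\nabla T_s(x)$. Hence $\int g(T_sx):\nabla T_s\nabla T_s^\top dx$ is minimal at $s=0$. Changing variables and differentiating gives \eqref{eq:stat}. In the sense of distributions, this says that $\dv g=\frac12\nabla e$.

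For \eqref{eq:stab}, let $Z\in\R^n$ be a random vector with a smooth, radial, compactly supported density $\kappa$, normalized by $\E[Z\otimes Z]=\Id$. Put
\[
x'=x+s\sigma(x)Z,\qquad\Xi=Z\otimes\nabla\sigma+\sigma\big((a\cdot Z)\Id-a\otimes Z\big),
\]
where $\sigma$ and $a$ are evaluated at $x$. For small $|s|$ and every value of $Z$, the map $x\mapsto x'$ is a diffeomorphism of $\Omega$. The $j$th column of $\Xi$ is $\partial_j\sigma\,Z+\sigma A_jZ$, where $A_j=\mathbf e_j\otimes a-a\otimes\mathbf e_j$ is skew-symmetric. Given $Z$, draw $Y$ with law $\mu_{x'}$, and let $\Lambda_x$ be the law of
\[
\big(Y,\;v(x',Y)(\Id+s\Xi)\big).
\]
Its $y$-marginal $\tilde\mu_x=\E\,\mu_{x'}$ belongs to $\PP(K)$ and equals $\mu_x$ near $\partial\Omega$.

We claim that $\Lambda$ satisfies \eqref{eq:cont}. Let $u=\langle\psi,\mu\rangle\in H^1(\Omega)$. The two sides of \eqref{eq:cont} are
\[
\partial_j\,\E\,u(x')=\E\big[\nabla u(x')\cdot(\mathbf e_j+s\,\partial_j\sigma\,Z)\big]\qquad\text{and}\qquad\E\big[\nabla u(x')\cdot(\Id+s\Xi)\mathbf e_j\big].
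\]
Their difference is
\[
\int_{\R^n}\nabla_\zeta\big[u(x+s\sigma(x)\zeta)\big]\cdot A_j\zeta\;\kappa(\zeta)\,d\zeta .
\]
This vanishes because $\zeta\mapsto\kappa(\zeta)A_j\zeta$ is smooth, compactly supported and divergence free. The claim follows. By minimality and Lemma~\ref{lem:bary},
\begin{equation}\label{eq:Q}
\int_\Omega e\le\Dir(\tilde\mu)\le Q_s(g):=\E\int_\Omega g(x+s\sigma Z):(\Id+s\Xi)(\Id+s\Xi)^\top dx .
\end{equation}

We expand $Q_s(g)$ in $s$. Changing variables from $x$ to $x'$ gives $Q_s(g)=\int g:N_s$. Here $N_s(x)$ is a symmetric matrix, independent of $g$, smooth in $(s,x)$, and equal to $\Id$ outside the support of $\sigma$. So $Q_s(g)$ is smooth in $s$, and its derivatives at $0$ are pairings of $g$ with fixed test functions. We may identify these by taking $g$ to be an arbitrary smooth symmetric field. The term of order $s$ is odd in $Z$, so it vanishes. The coefficient of $s^2$ is the integral of
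\[
\tfrac12\sigma^2\Delta e+2\sigma\,\E\big[(Z\cdot\nabla)g:\Xi\big]+g:\E\big[\Xi\Xi^\top\big].
\]
From $\E[Z\otimes Z]=\Id$ we compute
\begin{align*}
\E\big[(Z\cdot\nabla)g:\Xi\big]&=\nabla\sigma\cdot\dv g+\sigma\,a\cdot(\nabla e-\dv g),\\
\E\big[\Xi\Xi^\top\big]&=|\nabla\sigma|^2\,\Id+\sigma^2\big(|a|^2\,\Id+(n-2)\,a\otimes a\big).
\end{align*}
In the second line the two mixed terms are $\pm\sigma(a\otimes\nabla\sigma-\nabla\sigma\otimes a)$, and they cancel. For integrable $g$, the coefficient of $s^2$ is therefore
\[
\tfrac12\langle\Delta e,\sigma^2\rangle+\langle\dv g,\nabla(\sigma^2)\rangle+2\langle\nabla e-\dv g,\sigma^2a\rangle+\int_\Omega\Big[e|\nabla\sigma|^2+\sigma^2\big(e|a|^2+(n-2)\,a\cdot ga\big)\Big],
\]
with distributional pairings. It is nonnegative by \eqref{eq:Q}. Since $\dv g=\frac12\nabla e$, the first two terms cancel and the third equals $-\int e\dv(\sigma^2a)$. This proves \eqref{eq:stab}.
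\end{proof}

\subsection{Regularity -- second main result}

\begin{theorem}\label{thm:reg}
Let $K\subset\R^m$ be compact and let $\mu$ be a harmonic map into $\PP(K)$.
\begin{enumerate}[label=\rm(\roman*)]
\item In every dimension, $\sqrt e\in H^1_{\rm loc}(\Omega)$, and
\begin{equation}\label{eq:cacc}
\int_\Omega\sigma^2\,|\nabla\sqrt e|^2\le(n-1)\int_\Omega e\,|\nabla\sigma|^2,\qquad\sigma\in C_c^\infty(\Omega).
\end{equation}
\item Let $n\le5$. Let $\alpha\in(0,1)$ be arbitrary if $n=2$, and let $\alpha=0.73$, $0.46$, $0.21$ if $n=3$, $4$, $5$ respectively. Then $\mu$ has a representative such that, whenever $B_{2r}(x_0)\subset\Omega$ and $x,x'\in B_r(x_0)$,
\begin{equation}\label{eq:holder}
W(\mu_x,\mu_{x'})\le C\Big(\frac{|x-x'|}{r}\Big)^{\alpha}\Big(r^{2-n}\int_{B_{2r}(x_0)}e\Big)^{1/2}.
\end{equation}
The constant $C$ depends only on $n$ and $\alpha$.
\end{enumerate}
\end{theorem}

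\begin{proof}
In \eqref{eq:stab} use $a\cdot ga\le e|a|^2$, replace $a$ by a real multiple of itself, and optimize. We obtain
\[
\Big|\int e\dv(\sigma^2a)\Big|\le2\sqrt{n-1}\,\Big(\int e|\nabla\sigma|^2\Big)^{1/2}\Big(\int\sigma^2e|a|^2\Big)^{1/2}.
\]
Take first $\sigma=1$ on a subdomain containing the support of $a$. The Riesz representation theorem shows that $\nabla e=e\,\beta$ for a field $\beta\in L^2_{\rm loc}(e\,dx)$. In particular $e\in W^{1,1}_{\rm loc}$. For general $\sigma$ the same inequality then gives $\int\sigma^2e|\beta|^2\le4(n-1)\int e|\nabla\sigma|^2$. Since $|\nabla\sqrt{e+\delta}|^2\le\frac14e|\beta|^2$ for $\delta>0$, letting $\delta\to0$ proves (i).

For (ii), we first show that
\begin{equation}\label{eq:morrey}
\int_{B_\tau}e\le C\,\tau^{\,p}\int_{B_1}e,\qquad p=n-2+2\alpha,\quad0<\tau<\tfrac12,
\end{equation}
whenever the unit ball $B_1$ is contained in $\Omega$. Fix $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$. If $n=2$, then \eqref{eq:morrey} follows from \eqref{eq:cacc} with $\sigma=\chi$, the embedding of $H^1(B_{1/2})$ in $L^{2/(1-\alpha)}$, and H\"older's inequality.

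Let now $3\le n\le5$, and set
\[
k=\frac p2-1=\frac{n-4}2+\alpha,\qquad A=1+\frac{(n-2)\alpha}p,\qquad\lambda=\frac{1-\alpha}A .
\]
For $n=3,4,5$ we have $k=0.23,\,0.46,\,0.71$ and $A<1.3,\,1.32,\,1.2$ respectively. In each case
\begin{equation}\label{eq:cond}
Ak^2<(1-\alpha)^2 .
\end{equation}
Write $R=(|x|^2+\tau^2)^{1/2}$, $t=|x|^2/R^2\in[0,1]$ and $\omega=\chi^2R^{-p}$. We apply Proposition~\ref{prop:stab} with
\[
\sigma=\chi R^{-k},\qquad a=\lambda\,x/R^2,\qquad X=\omega\,x ,
\]
so that $\sigma^2a=\lambda X$. Terms containing $\nabla\chi$ are supported where $\frac12\le R\le2$. They are bounded by $C\int_{B_1}e$ uniformly in $\tau$, and we denote them by $\mathrm{Err}$. Identity \eqref{eq:stat} becomes
\[
\int\omega\,\frac{x\cdot gx}{R^2}=\int\omega\,\frac{pt-n+2}{2p}\,e+\mathrm{Err},
\]
and inequality \eqref{eq:stab} becomes
\[
0\le\int\omega\,\big[(k^2+\lambda^2)t-\lambda(n-pt)\big]\,e+(n-2)\lambda^2\int\omega\,\frac{x\cdot gx}{R^2}+\mathrm{Err}.
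\]
Together they give $0\le\int\omega\,\ell(t)\,e+\mathrm{Err}$, where
\[
\ell(t)=(k^2+\lambda^2)t-\lambda(n-pt)+(n-2)\lambda^2\,\frac{pt-n+2}{2p}.
\]
The function $\ell$ is affine and $\ell(0)<0$. Moreover, by \eqref{eq:cond},
\[
\ell(1)=k^2-2\lambda(1-\alpha)+A\lambda^2=k^2-\frac{(1-\alpha)^2}A<0 .
\]
Hence $\int\omega e\le C\int_{B_1}e$. As $\omega\ge(2\tau^2)^{-p/2}$ on $B_\tau$, this proves \eqref{eq:morrey}.

By translation and scaling, \eqref{eq:morrey} applies to every ball contained in $\Omega$. Let $(\nu_i)$ be a dense sequence in $\PP(K)$ and $u_i(x)=W(\mu_x,\nu_i)$. By \ref{s:comp} we have $|\nabla u_i|^2\le e$. Morrey's Dirichlet growth theorem \cite[Theorem~7.19]{gt} then bounds $|u_i(x)-u_i(x')|$ by the right-hand side of \eqref{eq:holder}, for $x,x'$ outside a null set independent of $i$. Since $W(\mu_x,\mu_{x'})=\sup_i|u_i(x)-u_i(x')|$ and $\PP(K)$ is complete, (ii) follows.
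\end{proof}

\subsection{Counterexamples in dimension six and higher}

In both examples $n\ge6$, $\Omega$ is the unit ball, $r=|x|$ and $\theta=x/r$. Minimality is checked with the calibration criterion of Lemma~\ref{lem:calib}. The coefficients of the calibrations are smooth away from the origin and homogeneous of degree $-1$ in $x$, so they belong to $H^1(\Omega)$.

\begin{example}[A discontinuous harmonic map; $K$ a sphere]\label{ex:sphere}
Let $K$ be the unit sphere of $\R^n$ and $\mu_x=\delta_\theta$. Testing \eqref{eq:cont} with the functions $(|y|^2-1)\psi(y)$ shows that every velocity $v$ of a map into $\PP(K)$ satisfies $y\cdot v_j=0$ almost everywhere. Set $\lambda=(n-2)/2\ge2$, $t=y\cdot\theta$, and
\[
N=\Id+(\lambda-1)\,\theta\otimes\theta,\qquad\phi=\frac{Ny}r,\qquad w=\frac{(\Id-y\otimes y)N}r .
\]
Then $\sum_j\nabla_y\phi_j\cdot v_j=w:v$ for all such $v$. For $|y|=1$ we have $r^2\dv_x\phi=((n-2)(\lambda-1)-1)t$ and $r^2|w|^2=|N|^2-|Ny|^2$, so
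\[
r^2\big(2\dv_x\phi+|w|^2\big)=2(2\lambda^2-2\lambda-1)\,t+(\lambda^2-1)(1-t^2)+n-1 .
\]
The right-hand side is concave in $t$, and its derivative at $t=1$ is $2\lambda(\lambda-2)\ge0$. Its maximum over $K$ is therefore attained at $y=\theta$. There $w=\nabla\theta$, which is the velocity of $\mu$. Thus $\mu$ is harmonic, and it has no continuous representative.
\end{example}

\begin{example}[A harmonic map that is not Lipschitz; $K$ a ball]\label{ex:clifford}
Let $P_1,\dots,P_n$ be symmetric $m\times m$ matrices with $P_iP_j+P_jP_i=2\delta_{ij}\Id$. One may take $m=2^n$ and the Kronecker products
\[
P_j=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(j-1)}\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes\begin{pmatrix}1&0\\0&1\end{pmatrix}^{\otimes(n-j)}.
\]
Write $P(\xi)=\sum_j\xi_jP_j$ and $P=P(\theta)$. Then $P^2=\Id$, and $\Pi_\pm=\frac12(\Id\pm P)$ are orthogonal projections of rank $m/2$. Let $K$ be the closed unit ball of $\R^m$. Define $\mu_x$ as the uniform probability measure on the sphere
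\[
\{y:\ Py=y,\ |y|=r^\alpha\},\qquad\text{where }\alpha>0\text{ and }\alpha(\alpha+n-2)=\frac{n-1}4 .
\]
We have $\alpha<\frac13$ and $W(\mu_x,\delta_0)=|x|^\alpha$, so $\mu$ is not Lipschitz near the origin. To see that it is harmonic, set
\[
N=\alpha\,\Pi_+-\frac{n-2}2\,\Pi_-,\qquad Q_j=\frac{\theta_j}r\,N+\frac12\,\partial_jP,\qquad\phi_j=\frac12\,y\cdot Q_jy,\qquad w_j=\nabla_y\phi_j=Q_jy .
\]

We first check that $w$ is a velocity of $\mu$. A radial motion of $x$ dilates the sphere with velocity $\alpha y/r=\sum_j\theta_jw_j$. Let $\xi\perp\theta$ be a unit vector. The matrix $J=P(\xi)P$ is skew-symmetric, and
\[
\exp(tJ/2)\,P\,\exp(-tJ/2)=P(\theta\cos t+\xi\sin t).
\]
A unit-speed motion of $x$ in the direction $\xi$ thus rotates the sphere with velocity $Jy/(2r)=P(\xi)y/(2r)=\sum_j\xi_jw_j$. This proves \eqref{eq:cont} away from the origin. It extends across the origin because $\langle\psi,\mu\rangle$ is bounded and $|w|\le Cr^{\alpha-1}$ on the support of $\mu_x$. The same rotations show that the trace of $\mu$ is Lipschitz.

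Next, $\partial_jP=(P_j-\theta_jP)/r$. Hence $\sum_j\theta_j\partial_jP=0$, $\sum_j(\partial_jP)^2=(n-1)\Id/r^2$ and $\Delta P=-(n-1)P/r^2$. It follows that
\[
r^2\sum_j\big(\partial_jQ_j+Q_j^2\big)=N^2+(n-2)N-\frac{n-1}2\,P+\frac{n-1}4\,\Id=-\frac{n^2-7n+7}4\,\Pi_- .
\]
For $n\ge6$ we have $n^2-7n+7>0$. Therefore $2\dv_x\phi+|w|^2\le0$, with equality on the support of $\mu_x$, and Lemma~\ref{lem:calib} applies.
\end{example}

\section{Application to relaxation gaps}\label{sec:gap}

Let $u$ minimize $\int_\Omega|\nabla u|^2$ among the $H^1$ maps with values in $K$ and with a given trace. When $K$ is the unit sphere of $\R^3$, this is the exchange energy of a ferromagnet. The occupation measure relaxation of this problem minimizes $\int|z|^2d\Lambda$ subject to \eqref{eq:liouville} with $b=\delta_u$ and to the constraint $y\in K$. By Lemma~\ref{lem:bary} its value is $M(b)$. For convex $K$ the relaxation is exact \cite{hkkr}. For nonconvex $K$ in low dimensions, every singularity produces a gap.

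\begin{proposition}\label{prop:gap}
If $n\le5$ and the minimizer $u$ has no representative that is continuous in $\Omega$, then
\[
M(b)<\int_\Omega|\nabla u|^2 .
\]
\end{proposition}
\begin{proof}
Otherwise $\delta_u$ is harmonic, by Example~\ref{ex:dirac}. Since $W(\delta_y,\delta_{y'})=|y-y'|$, Theorem~\ref{thm:reg} then gives a continuous representative of $u$.
\end{proof}

\begin{remark}
The map $x/|x|$ minimizes the Dirichlet energy among maps from the unit ball to the unit sphere with the same trace, for every $n\ge3$ \cite{bcl86,lin87}. By Proposition~\ref{prop:gap} and Example~\ref{ex:sphere}, the relaxation of this problem has a gap for $n=3,4,5$ and is exact for $n\ge6$.
\end{remark}

\appendix

\section{Maximum principle for the R\'enyi entropy}

The following lemma is a form of the maximum principle of Lavenant, Monsaingeon, Tamanini and Vorotnikov \cite{lmtv24}. We include a proof, based on their gradient flow perturbation, in order to have the statement on Lipschitz domains.

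We recall two known results. The first concerns the harmonic measures $\omega_x$ of a bounded Lipschitz domain. They have the same null sets as the surface measure, and for bounded $F$ the function $x\mapsto\int F\,d\omega_x$ has nontangential limit $F$ almost everywhere \cite{hw68,d77}. If $F$ is the trace of a bounded $H^1$ function, approximation by Lipschitz functions shows that this is also the harmonic extension of $F$ in $H^1(\Omega)$.

The second concerns the functional \eqref{eq:renyi}. For convex $K$ it is lower semicontinuous and convex along generalized geodesics of $\PP(K)$ \cite[Section~9.3]{ags}. By \cite[Theorems~2.4.15, 4.3.2 and 11.2.1]{ags}, it generates a continuous semigroup of contractions $S_t$ of $\PP(K)$, along which $\Ren$ is nonincreasing, and for all $\nu,\nu'$,
\begin{equation}\label{eq:evi}
\frac12\frac d{dt}W^2(S_t\nu,\nu')\le\Ren(\nu')-\Ren(S_t\nu)\qquad\text{for almost every }t>0 .
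\end{equation}
The speed of the flow and the slope of $\Ren$ at $S_t\nu$ are at most $\operatorname{diam}(K)/t$. Hence $S_t\nu$ and $\Ren(S_t\nu)$ are Lipschitz functions of $(t,\nu)\in[\delta,\infty)\times\PP(K)$ for every $\delta>0$.

\begin{lemma}\label{lem:max}
Let $K$ be convex with nonempty interior and let $\mu$ be a harmonic map into $\PP(K)$ with trace $b$. Then for almost every $x\in\Omega$,
\[
\Ren(\mu_x)\le h(x):=\int_{\partial\Omega}\Ren(b_\xi)\,d\omega_x(\xi).
\]
\end{lemma}
\begin{proof}
Let $t\ge t'$. Integrate \eqref{eq:evi} over $[t',t]$ with $S_{t'}\nu'$ in place of $\nu'$, and use the contraction property and the monotonicity of $\Ren$. This gives
\begin{equation}\label{eq:two}
W^2(S_t\nu,S_{t'}\nu')\le W^2(\nu,\nu')-2(t-t')\big(\Ren(S_t\nu)-\Ren(S_{t'}\nu')\big).
\end{equation}
By symmetry, \eqref{eq:two} also holds for $t<t'$.

Let $0\le\zeta\in C_c^\infty(\Omega)$ and let $\eta\in H^1_0(\Omega)$ solve $-\Delta\eta=\zeta$, so that $\eta\ge0$. For $\delta,\tau>0$ set
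\[
\tilde\mu_x=S_{\delta+\tau\eta(x)}\mu_x,\qquad G(x)=\Ren(\tilde\mu_x).
\]
By \ref{s:lines}, \ref{s:trace} and the Lipschitz property above, $\tilde\mu\in H^1$ has trace $S_\delta b$, and $G\in H^1(\Omega)$ has trace $\Ren(S_\delta b)\le\Ren(b)$. The harmonic function $h_\delta$ with the trace of $G$ therefore satisfies $h_\delta\le h$. Taking difference quotients in \eqref{eq:two} along lines gives
\[
|\partial_j\tilde\mu|^2\le|\partial_j\mu|^2-2\tau\,\partial_j\eta\,\partial_jG\qquad\text{almost everywhere.}
\]
Moreover $\int\nabla\eta\cdot\nabla G=\int\nabla\eta\cdot\nabla(G-h_\delta)=\int\zeta(G-h_\delta)$. Consequently
\[
2\tau\int_\Omega\zeta\,(G-h)\le\Dir(\mu)-\Dir(\tilde\mu).
\]
In particular $\Dir(\tilde\mu)$ stays bounded as $\delta\to0$. By \ref{s:lsc} and minimality, its lower limit is at least $\Dir(\mu)$. Letting $\delta\to0$ and then $\tau\to0$, and using Fatou's lemma and the lower semicontinuity of $\Ren$, we obtain $\int\zeta\,(\Ren(\mu)-h)\le0$. As $\zeta$ is arbitrary, the lemma follows.
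\end{proof}

\section{Calibration lemma}

This is the weak duality inequality for \eqref{opt:dir}; compare \cite{b03,l19}.

\begin{lemma}\label{lem:calib}
Let $\mu\colon\Omega\to\PP(K)$ have trace $b$ and a velocity $w$ defined on $\Omega\times K$. Let $\phi=(\phi_1,\dots,\phi_n)$, where each $\phi_j$ is a finite sum of products $\chi(x)\psi(y)$ with $\chi\in H^1(\Omega)$ and $\psi$ smooth. Assume the following.
\begin{itemize}
\item Every velocity $v$ of a map $\mu'\colon\Omega\to\PP(K)$ satisfies $\sum_j\nabla_y\phi_j\cdot v_j=w:v$ almost everywhere with respect to $\mu'_x\,dx$.
\item There is $H\in L^1(\Omega)$ such that, for almost every $x$, we have $2\dv_x\phi+|w|^2\le H(x)$ on $K$, with equality on the support of $\mu_x$.
\end{itemize}
Then $\mu$ is harmonic.
\end{lemma}
\begin{proof}
Let $\mu'$ be a competitor with trace $b$, and let $v=v^{\mu'}$. Almost everywhere with respect to $\mu'_x\,dx$,
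\[
|v|^2\ge2\,w:v-|w|^2\ge2\Big(\dv_x\phi+\sum_j\nabla_y\phi_j\cdot v_j\Big)-H .
\]
By \eqref{eq:cont} and Green's formula for products of $H^1$ functions, integration gives
\[
\Dir(\mu')\ge2\int_{\partial\Omega}\langle\phi(x,\cdot)\cdot\mathbf n,b_x\rangle\,d\mathcal H^{n-1}-\int_\Omega H .
\]
For the pair $(\mu,w)$ both pointwise inequalities are equalities. The right-hand side thus equals $\int_\Omega\int|w|^2d\mu_x\,dx$, which is at least $\Dir(\mu)$.
\end{proof}

\end{document}
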